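\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathsf U}
\newcommand{\g}{\mathrm g}
\newcommand{\gfs}{\g_{\rm FS}}
\newcommand{\Lop}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{\sc Theorem A}
\newtheorem*{corB}{\sc Corollary B}
\newtheorem*{thmC}{\sc Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Ricci flow just below quarter-pinching]{Ricci flow loses positive curvature just below quarter-pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

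\begin{document}

\begin{abstract}
We show that metrics arbitrarily close to the Fubini--Study metric develop negative Ricci curvature under Ricci flow, and that on $\C P^2$ they form a blowdown singularity. We also show that Ricci flow fails to preserve positive sectional curvature on every closed manifold of dimension at least $4$ that admits it.
\end{abstract}

\maketitle

\section{Introduction}

Applications of the Ricci flow $\frac{\partial}{\partial t}\g=-2\Ric_\g$ usually begin with a curvature condition that survives along it. On closed $3$-manifolds, both $\sec\geq0$ and $\sec>0$ survive, by Hamilton~\cite{ham82}. In higher dimensions, Brendle and Schoen~\cite{bs} proved that $1/4$-pinched metrics satisfy a preserved condition that implies $\sec\geq0$. Here a metric is \emph{$\delta$-pinched} if, after scaling, $\delta\leq\sec\leq1$.

Without pinching, the sign of the curvature can be lost. Bettiol and Krishnan~\cite{bk1} found metrics with $\sec\geq0$ on $S^4$, $\C P^2$, $S^2\times S^2$, and $\C P^2\#\overline{\C P^2}$ that instantly acquire negatively curved planes, and later perturbed them to examples with $\sec>0$ on $S^4$ and $\C P^2$~\cite{bk2}. The other known examples with $\sec>0$ are homogeneous, of dimensions $6$, $7$, $12$, $13$, and $24$, see B\"ohm and Wilking~\cite{bw}, Cheung and Wallach~\cite{cw}, and Gonz\'alez-\'Alvaro and Zarei~\cite{gz}. Some of these even develop negative Ricci curvature. DeVito, Gonz\'alez-\'Alvaro, and Zarei~\cite{dgz} recently showed that homogeneous metrics on spheres and projective spaces yield no further examples, so all other dimensions remained open.

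In this paper, we settle all dimensions, and determine the optimal pinching constant in the even ones. Let $\gfs$ be the Fubini--Study metric on $\C P^m$ with $1\leq\sec\leq4$, let $r$ be the distance to a point $o$, let $B=\{r=\frac\pi2\}\cong\C P^{m-1}$, and set
\begin{equation}\label{eq:geps}
\g_\eps=(1+\eps\sin^2r)^{-2}\,\gfs.
\end{equation}

\begin{thmA}
Let $m\geq2$ and $0<\eps\leq1$, and let $\g(t)$, $0\leq t<T$, be the maximal Ricci flow with $\g(0)=\g_\eps$. Its Ricci curvature is unbounded from below. If $m=2$, then the singularity is of Type~I, and for all $\tau_i\searrow0$ the flows $\tau_i^{-1}\g(T+\tau_it)$, based at a point of $B$, subconverge to the blowdown soliton of Feldman, Ilmanen, and Knopf~\cite{fik}.
\end{thmA}

\begin{corB}
For every $n\geq4$, there are metrics with $\sec>0$, on $\C P^{n/2}$ if $n$ is even and on $S^n$ if $n$ is odd, that evolve to metrics with Ricci curvature of mixed sign. If $n$ is even, they can be chosen $\delta$-pinched for any $\delta<\frac14$.
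\end{corB}

By \cite{bs}, the constant $\frac14$ cannot be improved. If one only asks for a negatively curved plane, then the topology of the manifold plays no role:

\begin{thmC}
Let $(M^n,\g)$, $n\geq4$, be a closed manifold with $\sec\geq0$, and with $\sec>0$ at some point. Then $\g$ is a $C^1$-limit of metrics with $\sec\geq0$ that immediately lose this property under Ricci flow. If $\g$ has $\sec>0$, then it is also a $C^1$-limit of metrics with $\sec>0$ that evolve to metrics with negatively curved planes.
\end{thmC}

This applies, for instance, to all compact rank one symmetric spaces of dimension $\geq4$, and to the positively curved $S^2\times S^2$ of Brendle and Hung~\cite{brh}.

The instability of $\gfs$ under conformal perturbations is due to Kr\"oncke~\cite{kr}, see also Knopf and \v Se\v sum~\cite{ks} and Li~\cite{li}. Garfinkle, Isenberg, Knopf, and Wu~\cite{gikw} conjectured, based on numerical simulations, that unstable perturbations on $\C P^2$ end in the blowdown soliton. Theorem~A confirms this for the family \eqref{eq:geps}, which agrees with theirs to first order in $\eps$, up to scaling. That soliton was used by M\'aximo~\cite{max} to show that $\Ric>0$ is not preserved, and Kim and Ozuch~\cite{ko} recently proved that it is dynamically stable.

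Our proof of Theorem~A uses cohomogeneity one Ricci flow. The quantity $u$ below, and the method of searching for preserved scale-invariant inequalities such as $|u|\leq1$ and $q\leq1$, come from Isenberg, Knopf, and \v Se\v sum~\cite{iks} and Appleton~\cite{app}. The main new point is that the \emph{order} of the three Ricci eigenvalues is preserved. This makes $u|_B$ monotone in time, and drives the metric near $B$ away from $\gfs$. Theorem~C is more elementary: we implant a germ of the kind found in~\cite{bk1} near a point of positive curvature.

Section~\ref{sec:cohom1} collects formulas for invariant metrics on $\C P^m$, and Section~\ref{sec:examples} describes the initial metrics. Their evolution is analyzed in Section~\ref{sec:flow}, where the above results are proved.

\section{Cohomogeneity one metrics}\label{sec:cohom1}

\subsection{Invariant metrics}
Fix $m\geq2$ and set $k=2m-2$. A tensor on $\C P^m$ is called \emph{invariant} if it is preserved by complex conjugation and by the group $\U(m)$ fixing $o=[1:0:\dots:0]$. The orbits are $\{o\}$, $B$, and the level sets $S^{2m-1}$ of $r$. Write the unit round metric on $S^{2m-1}$ as $\theta^2+\check\g$, where $\theta$ is the Hopf connection form and $\check\g$ is lifted from $\C P^{m-1}$. At a real point of a principal orbit, conjugation fixes the radial direction and reverses the Hopf direction, while $\U(m-1)$ fixes both and acts irreducibly on $\mathcal H=\ker\theta$. Thus, every invariant metric has the form
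\begin{equation}\label{eq:metric}
\g=\dd s^2+a^2\,\theta^2+b^2\,\check\g,\qquad \dd s=\zeta(r)\,\dd r.
\end{equation}
At $o$, the functions $a$ and $b$ are odd in arclength, with $a_s=b_s=1$. At $B$, the function $a$ is odd with $a_s=-1$, and $b$ is even and positive.

We use the coordinate $y$ given by $\dd y=a\,\dd s$, and \emph{primes always denote $\frac{\partial}{\partial y}$}. Smooth invariant functions are exactly the smooth functions of $y$ on a closed interval, whose right endpoint corresponds to $B$. Examples are
\[
w=b^2,\qquad q=\frac{a^2}{b^2},\qquad u=\frac{b\,b_s}{a},\qquad \eta=qu-a_s,
\]
of which the last three are scale-invariant. They satisfy
\begin{equation}\label{eq:first}
w'=2u,\qquad q'=-\frac{2\eta}{w},\qquad (a^2)'=2(qu-\eta).
\end{equation}
At $o$ we have $(w,q,u,\eta)=(0,1,1,0)$, and on $B$ we have $q=0$ and $\eta=1$. If $u\equiv1$, then $\g$ is K\"ahler. If $u\equiv-1$ near $B$, then $\g$ is K\"ahler there for the complex structure with the opposite sign on the plane $\mathcal H^\perp$, in which $B$ has normal bundle $\mathcal O(-1)$.

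\subsection{Curvature}
Let $e_0$ and $e_1$ be the unit radial and Hopf directions. By the Gauss and Codazzi equations, the curvature operator of \eqref{eq:metric} is a sum of two terms. The first is diagonal, and its eigenvalues on $e_0\wedge e_1$, $e_0\wedge\mathcal H$, $e_1\wedge\mathcal H$, and $\wedge^2\mathcal H$ are
\begin{equation}\label{eq:sec}
\begin{aligned}
K_{01}&=-\frac{a_{ss}}a=\eta'-qu'+\frac{2u\eta}w, & K_{02}&=-\frac{b_{ss}}b=-qu'+\frac{u\eta}w,\\
K_{12}&=\frac{a^2}{b^4}-\frac{a_sb_s}{ab}=\frac{q(1-u^2)+u\eta}w,\quad & K_{22}&=\frac{1-b_s^2}{b^2}=\frac{1-qu^2}w.
\end{aligned}
\end{equation}
The second has norm at most $C(m)\,(|1-q|+|\eta|)/w$, and its only contribution to the Ricci tensor is $3(1-q)/w$ on $\mathcal H$. The Ricci eigenvalues on $e_0$, $e_1$, and $\mathcal H$ are hence $R_0=K_{01}+kK_{02}$, $R_1=K_{01}+kK_{12}$, and
\begin{equation}\label{eq:R2}
R_2=-qu'+\frac{2m+2u\eta-2q-kqu^2}{w}.
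\end{equation}
Their differences are $R_1-R_0=kqS$ and $R_2-R_1=D$, where
\begin{equation}\label{eq:SD}
S=u'+\frac{1-u^2}{w},\qquad D=-\eta'+\frac{2m(1-q)-ku\eta}{w}.
\end{equation}
Both $S$ and $D$ are smooth, and vanish at $o$. We also record that
\begin{equation}\label{eq:R0}
R_0=\eta'-(k+1)qu'+\frac{2mu\eta}w=-D-(k+1)qu'+\frac{2m(1-q)+2u\eta}{w},
\end{equation}
and that $\Delta F=a^2F''+(2mqu-2\eta)F'$ for invariant functions $F$.

\section{On the examples}\label{sec:examples}

\subsection{Complex projective spaces}\label{sub:cp}
Let $\eps>0$, $x=\sin^2r$, and $\Omega=1+\eps x$. For the metric $\g_\eps$ we have $\dd y=\dd x/2\Omega^2$, and
\begin{equation}\label{eq:initial}
w=\frac{x}{\Omega^2},\quad \eta=1-q=x,\quad u=\frac{1-\eps x}{1+\eps x},\quad u'=-4\eps,\quad S=0,\quad D=2k\eps x\,\Omega.
\end{equation}
If $\eps\leq1$, then $u\geq0$, so $R_2\geq2m\Omega^2$ and $D=k\Omega^2(1-u)\leq k\Omega^2$. Therefore, $\scal=2mR_2-2D>0$. Moreover, the function
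\begin{equation}\label{eq:hinitial}
\frac{qu-2\eta}{w}=\frac1x-1-\eps^2x(1-x)-2\Omega^2
\end{equation}
is then decreasing in $x$.

\subsection{Odd-dimensional spheres}\label{sub:spheres}
Let $\pi\colon S^{2m+1}\to\C P^m$ be the Hopf bundle, with connection form $\vartheta$ and $\dd\vartheta=\pi^*\omega$. For a metric $\g$ on $\C P^m$ and $\lambda>0$, let $G_\lambda(\g)=\pi^*\g+\lambda^2\vartheta^2$. Every tangent plane has an orthonormal basis $X$, $\cos\varphi\,Y+\sin\varphi\,V$, with $X,Y$ horizontal and orthonormal, and $V$ vertical. By O'Neill's formulas, cf.~\cite{cdr}, its curvature is
\[
\cos^2\!\varphi\,\big(\sec_\g(X,Y)-\tfrac34\lambda^2\omega(X,Y)^2\big)\pm\lambda\cos\varphi\sin\varphi\,(\nabla_X\omega)(X,Y)+\tfrac14\lambda^2\sin^2\!\varphi\,|\iota_X\omega|^2.
\]
This is a quadratic form in $(\cos\varphi,\lambda\sin\varphi)$. For $\gfs$ we have $\nabla\omega=0$ and $|\iota_X\omega|=2$, so $G_\lambda(\g_\eps)$ has $\sec>0$ whenever $\eps$ and $\lambda$ are both sufficiently small.

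\subsection{Arbitrary manifolds}
Germs with $\sec>0$ can be glued into positively curved manifolds, see Dyatlov~\cite{dy} and B\"ar and Hanke~\cite{bh}. We need to allow germs with $\sec\geq0$.

\begin{proposition}\label{prop:implant}
Suppose $(M^n,\g)$ has $\sec>0$ at $p$, and let $\g_*$ be a metric with $\sec\geq0$ near $0\in\R^n$. There is a smooth family of metrics $\g^\lambda$, $\lambda\in[0,1]$, as $C^1$-close to $\g$ as desired and equal to $\g$ outside a small ball around $p$, such that on this ball $\g^0$ has $\sec\geq0$ and $\g^\lambda$ has $\sec>0$ for $\lambda>0$. Near $p$, the metric $\g^0$ is homothetic to the germ of $\g_*$.
\end{proposition}

\begin{proof}
Identify neighborhoods of $p$ and $0$ using normal coordinates of $\g$ and $\g_*$, and let $d$ be the distance to the origin. Let $\mu(d)\in[0,1]$ be smooth, nondecreasing, and constant near $0$, and let $f(d)$ satisfy $f_d=-d\,\mu$. On a small ball independent of $\mu$, we have $-\nabla^2f\geq\frac12\mu\,\g_*$ and $|\nabla f|^2\leq\mu\, d^2\leq\frac12\mu$, with respect to $\g_*$. So, for every plane $\sigma$,
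\begin{equation}\label{eq:conformal}
e^{2f}\sec_{e^{2f}\g_*}(\sigma)\geq\sec_{\g_*}(\sigma)-\operatorname{tr}_\sigma\nabla^2f-|\nabla f|^2\geq\tfrac12\mu.
\end{equation}
Taking $\mu\equiv1$, we see that $\tilde\g=e^{-d^2}\g_*$ has $\sec>0$ near the origin.

Let $\chi=\chi_0(-\kappa\log d)$, where $0\leq\chi_0\leq1$ vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Then $d\,|\partial\chi|+d^2|\partial^2\chi|=O(\kappa)$. Since $\g$ and $\tilde\g$ are both Euclidean up to $O(d^2)$, the metric $\g+\chi(\tilde\g-\g)$ tends to $\g$ in $C^1$ as $\kappa\searrow0$. On the support of $\chi$, its curvature tensor is $(1-\chi)\Rm_\g(0)+\chi\Rm_{\tilde\g}(0)+O(\kappa)$, so it has $\sec>0$ there for small $\kappa$.

This metric equals $\tilde\g$ for $d\leq2\rho$, for some $\rho>0$. Choose $\mu_0$ as above, equal to $0$ near $0$ and to $1$ for $d\geq\rho$. Set $\mu=\lambda+(1-\lambda)\mu_0$, and normalize $f$ so that $f=-d^2/2$ for $d\geq\rho$. Replacing $\tilde\g$ with $e^{2f}\g_*$ on $\{d\leq\rho\}$ changes the metric by $O(\rho)$ in $C^1$, and gives the desired $\g^\lambda$ by \eqref{eq:conformal}.
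\end{proof}

\section{Evolution under Ricci flow}\label{sec:flow}

Until the proof of Corollary~B, let $\g(t)$, $0\leq t<T$, be the maximal Ricci flow starting at $\g_\eps$, with $0<\eps\leq1$. It has $\scal>0$, so $T<\infty$. It is invariant, hence of the form \eqref{eq:metric}. Time derivatives are taken at fixed $r$, and $C$ and $c$ denote positive constants independent of $t$.

\subsection{Flow behavior}
The equations are simplest in terms of the operator
\[
\Lop F=\partial_tF-a^2F''-kqu\,F'.
\]

\begin{proposition}\label{prop:equations}
Let $\Gamma=(kqu-4\eta)/w$. Away from $o$, we have
\begin{align}
\Lop w&=-4m+4q-4u\eta,\label{eq:w}\\
\Lop q&=\tfrac{4q}{w}\big(m(1-q)-u\eta\big),\label{eq:q}\\
\Lop\eta&=\tfrac qw\big(4mu(1-q)-(4m+k+ku^2)\eta\big),\label{eq:eta}\\
\Lop u&=-4\eta u'+\Gamma(1-u^2),\label{eq:u}\\
\Lop S&=(2qu-6\eta)S'+c_1S+\tfrac{2(1-u^2)}{w}D,\label{eq:S}\\
\Lop D&=2(qu-\eta)D'+c_2D+\tfrac{2k}{w}\Big(\eta^2+q\big(2m(1-q)-(2m-1)u\eta\big)\Big)S,\label{eq:D}
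\end{align}
where $c_1$ and $c_2$ are smooth away from $o$, and tend to $-\infty$ at $o$.
\end{proposition}

\begin{proof}
The flow reads $\partial_t\zeta=-R_0\zeta$, $\partial_ta=-R_1a$, and $\partial_tb=-R_2b$. Thus,
\begin{equation}\label{eq:commute}
\partial_t(F')=(\partial_tF)'+(R_0+R_1)F'.
\end{equation}
Together with \eqref{eq:first}, this gives
\begin{equation}\label{eq:raw}
\begin{aligned}
\partial_tw&=-2R_2w, & \partial_tu&=-(wR_2)'+(R_0+R_1)u,\\
\partial_tq&=2qD,\quad & \partial_t\eta&=-a^2D'-kq\eta S.
\end{aligned}
\end{equation}
Substituting \eqref{eq:R2}, \eqref{eq:SD}, and $R_0+R_1=2\eta'-2mqu'+\big(4mu\eta+kq(1-u^2)\big)/w$ yields \eqref{eq:w}--\eqref{eq:u}. Since $S'=u''-2uS/w$, equation \eqref{eq:u} is equivalent to
\begin{equation}\label{eq:uS}
\partial_tu=a^2S'+ES,\qquad E=2mqu-4\eta.
\end{equation}
Differentiating \eqref{eq:SD} in time, we find
\begin{align*}
\partial_tS&=(\partial_tu)'+(R_0+R_1)u'-\tfrac{2u}w\partial_tu+2R_2\tfrac{1-u^2}w,\\
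\partial_tD&=-(\partial_t\eta)'-(R_0+R_1)\eta'-\tfrac1w\big(2m\,\partial_tq+k\eta\,\partial_tu+ku\,\partial_t\eta\big)+2R_2(D+\eta').
\end{align*}
Insert \eqref{eq:raw} and \eqref{eq:uS}, and use $2R_2-R_0-R_1=2D+kqS$. The terms with $S'$ cancel in the second equation, and we obtain \eqref{eq:S} and \eqref{eq:D} with
\[
c_1=E'+R_0+R_1+\tfrac{kq(1-u^2)-2uE}{w},\qquad c_2=2(D+\eta'+R_0)-\tfrac{4mq}w.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:max}
Let $T_1<T$, and let $F_i$ be finitely many smooth invariant functions on $(\C P^m\setminus\{o\})\times[0,T_1]$. Assume $F_i\geq0$ at $t=0$, and $\liminf_{r\to0}F_i\geq0$ uniformly in $t$. Suppose that there are a constant $K$ and functions $V_i$, with $V_i\leq0$ on $B$, such that $\Lop F_i\geq V_iF_i'+KF_i$ wherever $F_i=\min_jF_j<0$. Then all $F_i\geq0$.
\end{lemma}

\begin{proof}
Otherwise, $e^{-(K+1)t}\min_jF_j$ attains a negative minimum with $r>0$ and $t>0$, realized by some $F_i$. At this point, $\partial_tF_i\leq(K+1)F_i<KF_i$. Also $a^2F_i''+(kqu+V_i)F_i'\geq0$: this is clear off $B$, and on $B$ we have $a=q=0$ and $F_i'\leq0$. This contradicts the hypothesis.
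\end{proof}

In particular, the differential inequality holds if $\Lop F_i\geq V_iF_i'+\sum_jc_{ij}F_j$, where $c_{ij}\geq0$ for $i\neq j$ and the sums $\sum_jc_{ij}$ are bounded from above.

\begin{proposition}\label{prop:preserved}
Let $\gamma=\frac{3m-1}{m+1}$, so that $1<\gamma<m$. For all $t\in[0,T)$,
\begin{equation}\label{eq:cone}
|u|\leq1,\qquad|\eta|\leq1-q,\qquad\eta+\gamma q\geq1,\qquad S\geq0,\qquad D\geq0.
\end{equation}
Consequently, $|b_s|\leq1$, $|\Rm|\leq C/w$, and $-C\leq\partial_tw\leq0$.
\end{proposition}

\begin{proof}
All five inequalities hold at $t=0$ by \eqref{eq:initial}, and at $o$ for all $t$. We apply Lemma~\ref{lem:max} to them in order.

By \eqref{eq:u}, the functions $1\pm u$ solve linear equations with $V=-4\eta$ and zeroth order coefficients $\pm\Gamma(1\mp u)$. These are bounded from above, because $(1-u)/w$ is smooth and $\Gamma>0$ near $o$. Thus $|u|\leq1$.

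Next, let $F_\pm=1-q\mp\eta$. By \eqref{eq:q} and \eqref{eq:eta},
\[
\Lop F_\pm=\tfrac qw\Big(k(1\mp u)^2\,\tfrac{F_++F_-}2-(4m+k+ku^2\pm4u)F_\pm\Big).
\]
The off-diagonal coefficients are nonnegative, and the row sums are $-4m(1\pm u)q/w\leq0$. Thus $|\eta|\leq1-q$.

Let $F=\eta+\gamma q-1$ and $\nu=4m+k+ku^2+4\gamma u>0$. Then
\[
\Lop F=\tfrac qw\Big(\big(4m(u+\gamma)-\nu\big)(1-q)+(\gamma-1)q\nu-\nu F\Big).
\]
The expression $4m(u+\gamma)-\nu$ is concave in $u$. It vanishes at $u=-1$, and equals $4(m-1)(\gamma-1)>0$ at $u=1$. Hence $\Lop F\geq-q\nu F/w$, and $F\geq0$.

Finally, the off-diagonal coefficients in \eqref{eq:S} and \eqref{eq:D} are smooth on $\C P^m$, and are nonnegative by the first two inequalities. Thus $S,D\geq0$.

As for the consequences, $|b_s|=\sqrt q\,|u|\leq1$. By \eqref{eq:R2} and $S\geq0$, we have $R_2\leq C/w$. Since $\scal=2mR_2-2D-kqS>0$, each of $R_2$, $D$, and $qS$ lies in $[0,C/w]$. So $qu'$ and $\eta'$ are $O(1/w)$, and the claims follow from \eqref{eq:sec} and \eqref{eq:raw}.
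\end{proof}

In dimension $4$, there is one more preserved inequality, which prevents necks from forming.

\begin{proposition}\label{prop:concave}
If $m=2$, then $u'\leq0$ for all $t\in[0,T)$.
\end{proposition}

\begin{proof}
Let $j=qu-2\eta$ and $h=j/w=\Gamma/2$. We show that $u'\leq0$ and $h'\leq0$ together. Both hold at $t=0$, by \eqref{eq:initial} and \eqref{eq:hinitial}. At $o$ we have $u'\leq0$, because $S=0$ there, and $h'\to-\infty$.

In $\Lop(qu)=u\Lop q+q\Lop u-2a^2q'u'$ the terms with $u'$ cancel, and we obtain $\Lop j=\frac qw\big(u(18q-8)-(8+2u^2)j\big)$. Using \eqref{eq:w}, it follows that
\[
\Lop h=4qu\,h'+\frac{2qu(9q-4)}{w^2}+\frac{4(2-3q)}{w}h-2uh^2.
\]
Differentiating this equation and \eqref{eq:u} by means of \eqref{eq:commute}, we have
\begin{equation}\label{eq:pair}
\begin{aligned}
\Lop(u')&=(2qu-6\eta)u''+c_3u'+2(1-u^2)h',\\
\Lop(h')&=(6qu-2\eta)h''+c_4h'-\tfrac{2}{w^3}\big(wu'P+8Q\big).
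\end{aligned}
\end{equation}
Here $c_3=2j'-4uh+R_0+R_1$ is bounded from above, $c_4$ is smooth away from $o$, and
\[
P=j^2+q(4-9q),\qquad Q=3\eta^2+3(2q-1)u\eta+q(3q-1)u^2.
\]

We claim that $Q\geq0$ and $8Q\geq(1-u^2)P$. Recall that $\eta\geq1-\frac53q$, and note that
\[
8Q-j^2=20\eta^2+(52q-24)u\eta+q(23q-8)u^2.
\]

If $\frac49\leq q\leq1$, the discriminant $32(27q^2-58q+18)$ of this quadratic form is negative. So $8Q\geq j^2\geq P$, which proves the claim.

If $\frac38\leq q\leq\frac49$, then $\eta>\frac14$ and $20\eta+52q-24\geq\frac{56}3q-4\geq3$. So $8Q-j^2\geq\eta(20\eta+52q-24)>\frac34>q(4-9q)$, and $8Q\geq P\geq0$.

If $q\leq\frac38$, then $\eta\geq q$, $0<3(1-2q)\leq3\eta-q$, and $1-3q\leq\eta$. Therefore,
\[
Q\geq3\eta^2-(3\eta-q)\eta|u|-q\eta u^2\geq3\eta^2(1-|u|)\geq\tfrac32\eta^2(1-u^2),
\]
while $P\leq4\eta^2+4q\eta+4q(1-2q)\leq12\eta^2$. This proves the claim in all cases.

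Since $S\geq0$ means $wu'\geq-(1-u^2)$, the claim gives $wu'P+8Q\geq0$ wherever $u'\leq0$. Elsewhere, $wu'P+8Q\geq-wu'|P|$. On a compact time interval, the set $\{h'>0\}$ stays away from $o$, so on it the last term in \eqref{eq:pair} is at most a constant times $\max\{u',0\}$. Lemma~\ref{lem:max} now applies to $-u'$ and $-h'$.
\end{proof}

\subsection{The singular time}
Since $w$ is nonincreasing in time, the limit $w(r,T)$ exists. We first study the flow away from $B$, and then near $B$.

\begin{proposition}\label{prop:origin}
Let $0<r_0<\frac\pi2$ satisfy $w(r_0,T)>0$, and let $N=\{r\leq r_0\}$. On $N\times[0,T)$, we have $q\geq\cos^2r_0$ and $|\eta|\leq1-q\leq Cw$. If $u'$ is bounded from above on $N\times[0,T)$, then the curvature is bounded there.
\end{proposition}

\begin{proof}
As $\partial_tq=2qD\geq0$, we have $q\geq\cos^2r_0$ and $\int_0^TD\,\dd t\leq C$ on $N$. Equations \eqref{eq:w} and \eqref{eq:q} can be written as
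\[
(\partial_t-\Delta)w=-4m+4q(1-u^2),\qquad(\partial_t-\Delta)\log q=4m(1-q)/w.
\]
So $F=Kw-(\frac1q-1)$ satisfies $(\partial_t-\Delta)F\geq-4mF/w$ for each $K>0$. For large $K$, we have $F\geq0$ at $t=0$ and at $r=r_0$, and $F=0$ at $o$. By the maximum principle, $F\geq0$ on $N$, which proves the first statement.

Now suppose $u'\leq C$. By \eqref{eq:sec}, \eqref{eq:SD}, and \eqref{eq:R0}, on $N$ we have
\begin{equation}\label{eq:lower}
K_{02}\geq-C,\qquad R_0\geq-C-D,\qquad\Rm\geq-C-D,
\end{equation}
where the last inequality refers to the curvature operator. Let $s$ be the distance to $o$, and $s_0(t)$ the radius of $N$. The bound on $R_0$ shows that $s_0\leq C$, while $s_0\geq b(r_0,t)\geq c$. The bound on $K_{02}$ reads $b_{ss}\leq\kappa^2b$ for a constant $\kappa>0$, so $b/\sinh(\kappa s)$ is nonincreasing in $s$. Hence $cs\leq a\leq b\leq s$ on $N$. It follows that $|\Rm|\leq C/s^2$, and that balls of radius $\rho\leq s_0$ centered at $o$ have volume at least $c\rho^{2m}$.

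Assume that the curvature is unbounded. Choose $(p_i,t_i)$ at which $|\Rm|$ attains its maximum $\Lambda_i\to\infty$ over $N\times[0,t_i]$. Then $s(p_i,t_i)\leq C\Lambda_i^{-1/2}$. By Hamilton's compactness theorem~\cite{ham95}, the flows $\Lambda_i\,\g(t_i+t/\Lambda_i)$ based at $o$ subconverge to a complete nonflat ancient flow, with bounded curvature and Euclidean volume growth at each time.

On compact subsets of the limit spacetime, the unscaled function $w\leq s^2$ tends to $0$. Thus $q\to1$, and the scale-invariant integrals $\int D\,\dd t$ at fixed points tend to $0$. Moreover, $D$ is the gap between the largest and the second smallest Ricci eigenvalue, so its rescalings converge locally uniformly. Their limit is therefore $0$. By \eqref{eq:lower}, the limit flow has nonnegative curvature operator, and it is noncollapsed on all scales by volume comparison. However, Perelman~\cite[11.4]{per} proved that a complete, nonflat, noncollapsed ancient flow with bounded nonnegative curvature operator has asymptotic volume ratio $0$. This is a contradiction.
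\end{proof}

Let $\beta(t)$ and $u_B(t)$ be the values of $w$ and $u$ on $B$. By \eqref{eq:R2}, \eqref{eq:raw}, and \eqref{eq:uS},
\begin{equation}\label{eq:bolt}
\frac{\dd\beta}{\dd t}=-4(m+u_B),\qquad\frac{\dd u_B}{\dd t}=-4S|_B\leq0.
\end{equation}

\begin{proposition}\label{prop:collapse}
If $\beta(T)=0$, then $u_B\to-1$ as $t\nearrow T$. For all $\tau_i\searrow0$, the metrics $\tau_i^{-1}\g(T-\tau_i)$, based on $B$, subconverge smoothly to a complete $\U(m)$-invariant K\"ahler metric on $\mathcal O(-1)\to\C P^{m-1}$, on which $u\equiv-1$ and $w$ is unbounded.
\end{proposition}

\begin{proof}
By \eqref{eq:bolt}, $u_B$ decreases to some $\alpha\in[-1,1)$, and $\beta/(T-t)\to4(m+\alpha)>0$. Consider the flows $\g_i(t)=\tau_i^{-1}\g(T+\tau_it)$, $t\leq-1$, and let $\sigma$ be the $\g_i(-1)$-distance to $B$. The functions $b_i(\sigma,-1)$, extended by zero, are $1$-Lipschitz. They subconverge to a function that is positive on a maximal interval $[0,\ell)$, with $0<\ell\leq\infty$.

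On compact subsets of $\{\sigma<\ell\}$, the functions $w_i$ are bounded away from zero at time $-1$, hence at all earlier times. So the curvature is bounded there, and so are its derivatives by Shi's estimates~\cite{shi}. At time $-1$, the functions $a_i$ and $b_i$ solve $a_{\sigma\sigma}=-K_{01}a$ and $b_{\sigma\sigma}=-K_{02}b$, so they subconverge smoothly. The limit $a$ is a nonnegative nontrivial solution of a linear second order equation, so it has no zeros in $(0,\ell)$. Thus, the $\g_i(t)$ subconverge smoothly to an invariant Ricci flow on the disk bundle $\{\sigma<\ell\}$, for $t\leq-1$. It satisfies \eqref{eq:cone} and has $u_B\equiv\alpha$, so $S|_B\equiv0$.

In terms of arclength, \eqref{eq:S} gives
\[
\partial_tS\geq S_{ss}+\Big(5\frac{a_s}a+(k-4)\frac{b_s}b\Big)S_s+c_1S.
\]
Up to a smooth drift, the differential operator on the right is the radial Laplacian of the smooth metric $\dd s^2+a^2\g_{S^5}$ on a $6$-ball, whose center corresponds to $B$. By the strong maximum principle on this ball, $S\equiv0$. Then \eqref{eq:S} implies $(1-u^2)D\equiv0$. From now on we work at time $-1$, where
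\begin{equation}\label{eq:ode}
w'=2u,\qquad u'=-(1-u^2)/w.
\end{equation}

Suppose $\alpha>-1$. Then $|u|<1$ everywhere, by uniqueness for \eqref{eq:ode}, so $D\equiv0$. The limit is Einstein, with constant $R_2|_B=2(m+\alpha)/\beta>0$. By Myers' theorem, $\ell<\infty$, and hence $w\to0$ as $\sigma\nearrow\ell$. Let $\hat\g$ be the multiple of the metric \eqref{eq:geps} with parameter $\frac{1-\alpha}{1+\alpha}$ that has the same value of $w$ on $B$. Normalize $y=0$ on $B$ for both metrics. By \eqref{eq:initial}, $\hat\g$ also solves \eqref{eq:ode}, with the same data at $y=0$. So the two metrics have the same functions $w$ and $u$, on the same interval $(y_*,0]$.

For any solution of \eqref{eq:ode}, formulas \eqref{eq:first} and \eqref{eq:SD} give
\[
D=\mathcal M(a^2)+\frac{2m}w,\qquad\mathcal M\chi=\frac12\chi''+\frac{(m-2)u}{w}\chi'-\frac{2m-1+(k-1)u^2}{w^2}\chi.
\]
Thus $\chi=\hat a^2-a^2$ satisfies $\mathcal M\chi=\hat D>0$ and $\chi(0)=\chi'(0)=0$. It follows that $\chi>0$ and $\chi'<0$ for small $y<0$. This persists on all of $(y_*,0)$, since $\chi''>0$ at any point where $\chi'=0$ and $\chi>0$. But $\chi<\hat a^2\to0$ as $y\searrow y_*$, a contradiction.

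Therefore $\alpha=-1$, and $u\equiv-1$ by \eqref{eq:ode}. So $b_\sigma=\sqrt q>0$ for $\sigma>0$, hence $\ell=\infty$ and the limit is complete and K\"ahler. As $a\leq b\leq b(0)+\sigma$, the integral $\int^\infty\dd\sigma/a$ diverges, so the underlying complex manifold is all of $\mathcal O(-1)$. Finally, wherever $q<1/\gamma$ we have $\eta>0$, so $q$ increases with $\sigma$ there. Thus $q\geq c$ for $\sigma\geq1$, and $b\to\infty$.
\end{proof}

\subsection{Curvature evolution}
We can now prove the results in the Introduction.

\begin{proof}[Proof of Theorem A]
First, suppose $\beta(T)=0$. The inequality $\eta+\gamma q\geq1$ is an equality on $B$, so $(\eta+\gamma q)'\leq0$ there, that is, $\eta'\leq2\gamma/\beta$. By \eqref{eq:R0} and Proposition~\ref{prop:collapse}, and since $\gamma<m$,
\[
R_0|_B\leq\frac{2(\gamma+m\,u_B)}{\beta}\longrightarrow-\infty\qquad\text{as }t\nearrow T.
\]

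Next, suppose $\beta(T)=b_0^2>0$. As long as $b\geq b_0/2$ on a tube $\{r\geq r_0\}$, its curvature is bounded by $4C/b_0^2$, so its radius grows at most by a factor independent of $r_0$. Choose $r_0$ so close to $\frac\pi2$ that this radius remains below $b_0/2$. Since $|b_s|\leq1$ and $b|_B\geq b_0$, the inequality $b>b_0/2$ then persists on the tube for all $t<T$. The curvature is thus bounded on the tube, and must be unbounded on $N=\{r\leq r_0\}$. By Proposition~\ref{prop:origin}, $u'$ is unbounded from above on $N$, and by \eqref{eq:R0}, $R_0$ is unbounded from below. This proves the first statement.

Let $m=2$. Proposition~\ref{prop:concave} excludes the second case, so $\beta(T)=0$. By Proposition~\ref{prop:collapse}, $w/(T-t)$ is unbounded. Since $\partial_tw\geq-C$, there is $0<r_0<\frac\pi2$ with $w(r_0,T)>0$. The curvature is bounded on $\{r\leq r_0\}$, by Propositions~\ref{prop:concave} and~\ref{prop:origin}. On $\{r\geq r_0\}$, the inequality $w''=2u'\leq0$ gives $w\geq\min\{w(r_0,t),\beta(t)\}\geq c(T-t)$. Hence $|\Rm|\leq C/(T-t)$ everywhere, i.e., the singularity is of Type~I.

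On $B$ we have $R_2\geq c/(T-t)$. At such points of a Type~I flow, the rescalings $\tau_i^{-1}\g(T+\tau_it)$ subconverge to a nonflat gradient shrinking soliton, by Enders, M\"uller, and Topping~\cite{emt}. By Proposition~\ref{prop:collapse}, it is a complete K\"ahler soliton on $\mathcal O(-1)\to\C P^1$, and it has bounded curvature. The only such shrinking soliton is the blowdown soliton, see \cite{fik} and \cite[Thm.~E]{cds}.
\end{proof}

\begin{proof}[Proof of Corollary B]
If $n=2m$, the claim follows from Theorem~A, since $\g_\eps\to\gfs$ smoothly as $\eps\searrow0$, and $\scal>0$ is preserved.

Let $n=2m+1$. Fix $\eps$ small as in Subsection~\ref{sub:spheres}, and $t_1<T$ such that $\g(t_1)$ has a negative Ricci eigenvalue. Consider the Ricci--DeTurck flow on $S^n$ that starts at $G_\lambda(\g_\eps)$, with time-dependent background $G_\lambda(\g(t))$. Using horizontal lifts and the unit vertical field, identify circle-invariant tensors on $S^n$ with tensors on the bundle $T\C P^m\oplus\R$. The connection and curvature of the background then depend polynomially on $\lambda$. At $\lambda=0$, they are those of the product flow $\g(t)+\dd z^2$.

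The Ricci--DeTurck equation thus becomes a strictly parabolic quasilinear system on $\C P^m$ that depends smoothly on $\lambda\in\R$. For $\lambda=0$, it is solved on $[0,t_1]$ by the background itself. By continuous dependence on parameters, for small $\lambda>0$ the solution exists on $[0,t_1]$ and is $C^2$-close to the background. So the Ricci flow of the positively curved metric $G_\lambda(\g_\eps)$ has a negative Ricci eigenvalue at time $t_1$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The quotient of the product $S^3\times\R^2$ by the diagonal circle action has $\sec\geq0$. Its metric is of the form \eqref{eq:metric}, with $m=2$, $b\equiv1$, and $a^2=s^2/(1+s^2)$. The planes $e_0\wedge X$, $X\in\mathcal H$, are flat. We repeat the computation of \cite{bk1} for them. By \eqref{eq:R2}, $R_2=4-2a^2$. Since $b$ is constant, the first variation of $-b_{ss}/b$ in the direction $-2\Ric$ is
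\[
(R_2)_{ss}=-2(a^2)_{ss},
\]
which is negative for small $s>0$. Let $\g_*$ be the germ, at such a point, of the product of this metric with flat $\R^{n-4}$, and let $\g^\lambda$ be given by Proposition~\ref{prop:implant}.

The metric $\g^0$ has $\sec\geq0$. The first variation of sectional curvature under Ricci flow depends only on the germ of the initial metric, and its sign is invariant under homotheties. So a flat plane of $\g^0$ is negatively curved for all small $t>0$. Fix one such time. By continuous dependence on initial data~\cite{bgi}, the flow of $\g^\lambda$ also has a negatively curved plane at that time if $\lambda>0$ is small. If $\g$ has $\sec>0$, then so do these metrics $\g^\lambda$.
\end{proof}

\begin{remark}
Several questions are left open. For $m\geq3$, Proposition~\ref{prop:collapse} gives a K\"ahler blow-up limit if $B$ collapses at time $T$, but we have not excluded that a singularity forms elsewhere first. We do not determine the optimal pinching constant in odd dimensions, nor whether Theorem~A has an analogue on the quaternionic projective spaces or the Cayley plane. We also do not know whether metrics with $\sec>0$ on even-dimensional spheres can develop negative Ricci curvature.
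\end{remark}

\end{document}
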